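\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\underline}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Global stability and instability of planar current-vortex sheets in the two-dimensional ideal incompressible MHD}
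\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A planar current-vortex sheet separates two ideal plasmas with horizontal magnetic fields $ke_1$ and $le_1$. Cai and Lei proved that the sheet at rest is globally nonlinearly stable if $|k|=|l|\ne0$, and asked what happens for different strengths. We prove that it is then unstable. Arbitrarily small smooth, compactly supported perturbations break down or become arbitrarily large in the same norm, and a generic perturbation has no uniformly bounded global solution. The same holds for every nonzero velocity jump smaller than $|k|+|l|$. For equal strengths we extend the theorem of Cai and Lei to data that are small only in a translation invariant $C^{1,\alpha}$ norm. The instability comes from a pointwise identity, which shows that every nontrivial smooth finite energy solution of the Hamilton--Il'insky--Zabolotskaya equation on the line blows up in finite time.
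\end{abstract}

\tableofcontents

\section{Introduction}

An incompressible plasma without viscosity or resistivity is described by the ideal magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\p_tu+u\cdot\nabla u+\nabla p=h\cdot\nabla h,\qquad
\p_th+u\cdot\nabla h=h\cdot\nabla u,\qquad \dv u=\dv h=0
\end{equation}
for the velocity $u$, the magnetic field $h$ and the total pressure $p$. In a current-vortex sheet, two such plasmas slide along a moving interface. We work in the strip
\[
\Om=\R\times(-d,\hat d),\qquad d+\hat d=2,\qquad d_*=\min(d,\hat d)>0 .
\]
The graph $\Ga_f=\{x_2=f(t,x_1)\}$ divides $\Om$ into a lower part $\Om_f$ and an upper part $\hat\Om_f$. A hat marks quantities in $\hat\Om_f$, and an underline marks traces on $\Ga_f$. System \eqref{mhd} holds in each part, all fields are tangent to the walls, and
\begin{equation}\label{bc}
p=\hat p,\qquad u\cdot N_f=\hat u\cdot N_f=\p_tf,\qquad h\cdot N_f=\hat h\cdot N_f=0\quad\text{on }\Ga_f,
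\end{equation}
where $N_f=(-\p_1f,1)$. The planar sheets are the steady solutions
\begin{equation}\label{planar}
(u,h,\hat u,\hat h,f)=(u_0e_1,\ ke_1,\ \hat u_0e_1,\ le_1,\ 0).
\end{equation}

Cai and Lei \cite{CL} proved that \eqref{planar} is globally nonlinearly stable when $u_0=\hat u_0$ and $|k|=|l|\ne0$. They left the case $|k|\ne|l|$ as an open problem. In this paper we decide the stability of every planar sheet with
\begin{equation}\label{range}
|u_0-\hat u_0|<|k|+|l| .
\end{equation}
This range contains all magnetized sheets at rest. None of the sheets in it has a growing normal mode, yet only those of Cai and Lei are nonlinearly stable. For these we also weaken the hypotheses on the data.

\subsection{Review of related works}

For incompressible current-vortex sheets, a priori estimates are due to Coulombel, Morando, Secchi and Trebeschi \cite{CMST}. Local well-posedness under the Syrovatskij condition is due to Sun, Wang and Zhang \cite{SWZ}; see also Liu and Xin \cite{LX}.

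Without an interface, global solutions near a constant field were constructed by Bardos, Sulem and Sulem \cite{BSS} in weighted H\"older spaces. Later results, which allow viscosity, are due to He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CL18}, and Wei and Zhang \cite{WZ1,WZ2}.

With an interface, the closest work is \cite{CL}. Its data are small in $H^3$ with the weight $\langle x_1\rangle^{5\mu}$ and in $H^s$ with the weight $\langle x_1\rangle^{2\mu}$, where $s\ge4$ and $1/2<\mu\le3/5$. Cai \cite{Cai} recently treated the plasma-vacuum problem with zero vacuum field, in $H^s$, $s\ge4$, with the weight $\langle x_1\rangle^{2\mu}$.

Al\`i and Hunter \cite{AH} formally derived an amplitude equation for weakly nonlinear waves on a current-vortex sheet. It coincides with a model of Hamilton, Il'insky and Zabolotskaya \cite{HIZ} for Rayleigh waves. Hunter \cite{Hu} proved short time existence for it, and Pierre and Coulombel \cite{PC} used it to build approximate solutions of the MHD problem. Computations in \cite{AH} indicate that its solutions form singularities. We are not aware of an earlier proof of this.

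\subsection{Els\"asser variables}

Put $Z_\pm=u\pm h$, $z_\pm=u_0\pm k$ and $\La_\pm=Z_\pm-z_\pm e_1$. Define $\hat Z_\pm$, $\hat z_\pm=\hat u_0\pm l$ and $\hat\La_\pm$ likewise. When no hat appears in a formula, it is meant on both sides of the interface, and norms are summed over the two sides. We write $\La=(\La_+,\La_-)$. The problem becomes
\begin{equation}\label{els}
\begin{cases}
(\p_t+Z_\mp\cdot\nabla)\La_\pm+\nabla p=0,\quad \dv\La_\pm=0&\text{in }\Om\setminus\Ga_f,\\
\La_\pm\cdot N_f=(\p_t+z_\pm\p_1)f,\quad p\text{ is continuous}&\text{on }\Ga_f,\\
\La_\pm\cdot e_2=0&\text{on }\p\Om.
\end{cases}
\end{equation}
The data $(\La,f,\p_tf)|_{t=0}=(\La^0,f^0,v^0)$ are always assumed to satisfy the divergence and boundary constraints, with $f^0\to0$ at infinity.

Fix $0<\al<1$. By a \emph{solution} on $[0,T]$ we mean one for which
\begin{equation}\label{class}
\begin{gathered}
\|(\La,f,\p_1f,\p_tf)\|_{C^{1,\al}},\quad \|(\La,f)\|_{L^2},\quad \|\nabla p\|_{L^\infty},\quad \operatorname{dist}(\Ga_f,\p\Om)^{-1}
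\end{gathered}
\end{equation}
are bounded on $[0,T]$. Throughout, $(X,X_\Ga)$ is one of the pairs
\[
(C^{m,\al},C^{m,\al}),\quad m\ge1,\qquad\text{or}\qquad (H^s,H^{s-1/2}),\quad s\ge3,
\]
with $m$ and $s$ integers. A global solution is \emph{uniformly bounded in $X$} if the quantities \eqref{class} and $\|\La\|_X$ are bounded on $[0,\infty)$.

\subsection{Main results}

Suppose first that $u_0=\hat u_0$ and $|k|=|l|\neq0$. The problem is invariant under Galilean transformations, under rescaling of time and fields, and under $h\to-h$ on either side. So we may assume $z_\pm=\hat z_\pm=\pm1$. We measure the two families of waves near $x_1=a$ by
\[
\rho^X_\pm(t,a)=\|\La_\pm(t)\|_{X(\{|x_1-a|<1\})}+\|(\p_t\pm\p_1)f(t)\|_{X_\Ga(a-1,a+1)},
\]
and put $\cE^X=\sum_\pm\int_\R\rho^X_\pm(0,a)\,da$. For $X=C^{1,\al}$ we omit the superscript.

\begin{thm}\label{T1}
Let $z_\pm=\hat z_\pm=\pm1$. There are $\epsilon_0,C>0$, depending only on $X$, $\al$ and $d_*$, with the following property. If $\cE\le\epsilon_0$ and $\cE^X<\infty$, then \eqref{els} has a global solution that is uniformly bounded in $X$. For all $t\ge0$ and $a\in\R$,
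\begin{align}
\rho_\pm(t,a)&\le C\sup_{a'}e^{-|a\pm t-a'|/2}\rho_\pm(0,a'),\label{env1}\\
\rho^X_\pm(t,a)&\le C(1+\cE^X)\sup_{a'}e^{-|a\pm t-a'|/2}\rho^X_\pm(0,a').\label{env2}
\end{align}
If $m\ge2$ or $s\ge4$, it is the only solution with $\La$ bounded in $C^{2,\al}$ on finite time intervals.
\end{thm}

For the other sheets, let $\mathcal X^{m,\al}$ be the space of data whose local $C^{m,\al}$ norms are integrable in $x_1$. It is an open subset of a Banach space; see Section \ref{S:generic}.

\begin{thm}\label{T2}
Assume \eqref{range}, and assume that $|k|\ne|l|$ or $u_0\ne\hat u_0$.
\begin{enumerate}
\item[(i)] For every $X$ and all $\eta,K>0$ there are a time $T<\infty$ and a datum, smooth on each side of the interface and supported in $\{|x|<\eta\}$, such that
\[
\|\La^0\|_X+\|\p_1f^0\|_{X_\Ga}+\|v^0\|_{X_\Ga}\le\eta,
\]
and no solution on $[0,T]$ with this datum satisfies $\sup_{[0,T]}\|\La\|_X\le K$.
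\item[(ii)] For every $m\ge1$, the data that have a global solution uniformly bounded in $C^{m,\al}$ form a meagre subset of $\mathcal X^{m,\al}$.
\end{enumerate}
\end{thm}

The data in (i) are small with any spatial weight. Hence, in the range \eqref{range}, \emph{a planar sheet is globally nonlinearly stable if and only if $u_0=\hat u_0$ and $|k|=|l|$.}

Theorem \ref{T2} rests on a result for the amplitude equation. Let $\cB$ be the bilinear Fourier multiplier on $\R$ with symbol
\[
b(\xi_1,\xi_2)=\frac{2|\xi_1|\,|\xi_2|\,|\xi_1+\xi_2|}{|\xi_1|+|\xi_2|+|\xi_1+\xi_2|}.
\]
Since $b\le|\xi_1+\xi_2|\,|\xi_1\xi_2|^{1/2}$, it maps $\dot H^{1/2}\times\dot H^{1/2}$ continuously into distributions. The Hamilton--Il'insky--Zabolotskaya equation, differentiated once in $x$, reads
\begin{equation}\label{hiz}
\p_\tau\p_xF+\gamma|D|\cB(F,F)=0,\qquad \gamma\ne0,
\end{equation}
where $|D|$ has symbol $|\xi|$. Let $\cW$ be the space of real functions $F$, modulo constants, with $F\in\dot H^{1/2}(\R)$ and $F'\in C^{1,\al}(\R)$.

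\begin{thm}\label{T3}
Let $F$ be a solution of \eqref{hiz} on $[0,T]$ that is bounded in $\cW$, with $\|F\|_{\dot H^{1/2}}\le E$ and with nonconstant initial value $F_0$. Then $m_0=\sup_x\,(\sgn\gamma)F_0'(x)$ is positive, and
\[
T\le \frac{CE}{|\gamma|\,m_0^2}
\]
with an absolute constant $C$. In particular, no nonzero solution in $H^r(\R)$, $r>5/2$, is global.
\end{thm}

\begin{rem}
Theorem \ref{T1} contains the main theorem of \cite{CL}. For the data of that paper, $2\p_1f^0$ is the derivative of a difference of decaying stream functions (see Section \ref{S:energy}). So $f^0$ has the same limit at both ends, and we take this limit as height zero. By Cauchy--Schwarz, $\cE$ is small once the data are small at the $H^3$ level with the weight $\langle x_1\rangle^\nu$, for any $\nu>1/2$. By \eqref{env2} and Young's inequality, for every $\nu\ge0$,
\[
\int\langle a\pm t\rangle^{2\nu}\rho^X_\pm(t,a)^2\,da\le C_\nu(1+\cE^X)^2\int\langle a\rangle^{2\nu}\rho^X_\pm(0,a)^2\,da .
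\]
With $X=H^3$ and $X=H^s$ this is the weighted energy bound of \cite{CL}. The ghost weight bound also follows from \eqref{env2}, because $\langle a\mp t\rangle^{-2\mu}$ is integrable along the lines $a\pm t=\mathrm{const}$. Finally $|f|\le C(\rho_++\rho_-)$ by \eqref{trace}. Theorem \ref{T1} itself needs no decay rate, and the norms above $C^{1,\al}$ may be large.
\end{rem}

\subsection{Main ideas and sketch of the proof}

\subsubsection{Equal strengths: transport equations and the null condition}

As in \cite{CL}, every nonlinear term couples a left Alfv\'en wave to a right one. As in \cite{SWZ,CL}, the sum of the two normal derivatives of the pressure is one derivative smoother than either of them. We prove this gain by reflection, in coordinates that are conformal on the interface. We then diagonalize the interface equation exactly; a related use of characteristic derivatives appears in \cite{Cai}. The problem becomes a system of transport equations, and each family stays below a travelling copy of its initial envelope. The use of integrable envelopes is adapted from Wei and Zhang \cite{WZ2}.

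\subsubsection{Different strengths: steepening of surface waves}

In the other cases the interface carries a wave whose speed differs from all four Alfv\'en speeds. This wave interacts with itself, and its profile is governed by \eqref{hiz}. The main observation is that \eqref{hiz} can be written as
\begin{equation}\label{key}
\big(\p_\tau-2\gamma(|D|F)\,\p_x\big)F_x=\frac{3\gamma}{\pi}\int_\R\frac{\big(F(x+s)-F(x)-sF_x(x)\big)^2}{s^4}\,ds .
\end{equation}
This is a higher order relative of the pointwise identity of C\'ordoba and C\'ordoba \cite{CC}. The slope is monotone along characteristics, and the energy bound makes it blow up.

To return to the MHD problem we argue by contradiction. If the solutions stayed bounded, a rescaled sequence would converge to a smooth solution of \eqref{hiz} that lives too long. All other waves leave every compact set in this limit, as acoustic waves do in the low Mach number limit \cite{MS}. Generic growth then follows by a Baire argument, in the spirit of \cite{Ha}.

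\subsection{Further discussions}

\begin{itemize}
\item Theorem \ref{T2} shows that solutions break down or grow. It does not decide between the two. Finite time blow-up is proved here for \eqref{hiz}, but not for \eqref{els}.
\item In Theorem \ref{T2} the data and the solution are measured at the same regularity, as in \cite{CL}. We do not exclude bounds in a low norm for data that are small in a higher one.
\item The condition \eqref{range} gives a positive conserved energy. We do not treat larger velocity jumps, or three dimensions.
\end{itemize}

Section \ref{S:energy} introduces the stream functions and the energy. Sections \ref{S:prelim} and \ref{S:pressure} contain the elliptic estimates, and Section \ref{S:global} proves Theorem \ref{T1}. Theorem \ref{T3} is proved in Section \ref{S:hiz} and Theorem \ref{T2} in Section \ref{S:unstable}. The last two sections do not use Sections \ref{S:prelim}--\ref{S:global}.

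\section{Stream functions, energy and surface wave speeds}\label{S:energy}

Let $\nabla^\perp=(-\p_2,\p_1)$. On each side write $\La_\pm=\nabla^\perp\psi_\pm$, with $\psi_\pm=0$ on the wall. Then $\p_1\ud{\psi_\pm}=\ud{\La_\pm}\cdot N_f=(\p_t+z_\pm\p_1)f$. Since $\psi_\pm$ and $f$ vanish at infinity, there is a single function $\phi$ such that
\begin{equation}\label{trace}
\ud{\psi_\pm}=\phi+z_\pm f,\qquad \ud{\hat\psi_\pm}=\phi+\hat z_\pm f,\qquad \p_1\phi=\p_tf .
\end{equation}

Condition \eqref{range} says that the segment with endpoints $z_\pm$ and the segment with endpoints $\hat z_\pm$ have a common relative interior point $z_*$, and that they are not both single points. So there are positive numbers $\beta_\pm,\hat\beta_\pm$ with
\[
\beta_++\beta_-=\hat\beta_++\hat\beta_-=1,\qquad
\beta_+z_++\beta_-z_-=\hat\beta_+\hat z_++\hat\beta_-\hat z_-=z_* .
\]

\begin{lem}\label{L:energy}
Under \eqref{range}, every solution satisfies $\|\La(t)\|_{L^2}\le C\|\La^0\|_{L^2}$. The constant depends only on $z_\pm,\hat z_\pm$, and is the same for strips of any width.
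\end{lem}

\begin{proof}
The function $\psi_*=\beta_+\psi_++\beta_-\psi_-$ vanishes on the walls. By \eqref{trace} it is continuous across $\Ga_f$. Both fields $Z_\pm$ transport the interface, so
\[
\frac{d}{dt}\int_\Om\big(\beta_+|\La_+|^2+\beta_-|\La_-|^2\big)=-2\int_\Om\nabla^\perp\psi_*\cdot\nabla p=0 .
\]
To justify this, insert a cutoff that falls from $1$ to $0$ on $R<|x_1|<R+1$. The errors tend to zero as $R\to\infty$, because $\nabla p$ is bounded and $\La,\psi_*$ vanish at infinity.
\end{proof}

\begin{lem}\label{L:frame}
Under the hypotheses of Theorem \ref{T2}, there is a Galilean frame in which
\begin{equation}\label{frame}
z_+z_-=-\hat z_+\hat z_-\ne0,\qquad \kappa:=\tfrac12(z_++z_-+\hat z_++\hat z_-)\ne0 .
\end{equation}
\end{lem}

\begin{proof}
The polynomial $(z_+-c)(z_--c)+(\hat z_+-c)(\hat z_--c)$ is negative at $c=z_*$, so it has two distinct real roots. If the first product vanished at both roots, so would the second. Then $\{z_+,z_-\}=\{\hat z_+,\hat z_-\}$, which is the excluded case. Choose a root at which the first product is nonzero, and pass to the frame moving with that speed. The polynomial becomes $2c(c-\kappa)$, and \eqref{frame} follows.
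\end{proof}

\section{Preliminary weighted estimates}\label{S:prelim}

In Sections \ref{S:prelim}--\ref{S:global} we take $z_\pm=\hat z_\pm=\pm1$. We use a reference copy of $\Om$ with coordinates $(x,y)$, cut into two halves by $\{y=0\}$. A prime denotes $\p_x$ on the line.

\subsection{Local norms and weights}

For $j=0,1,2$, let $X^j=C^{m-1+j,\al}$ in the H\"older case. In the Sobolev case let $X^j=H^{s-1+j}$ on the two halves and $X^j=H^{s-3/2+j}$ on the line. For $0\le\lambda\le1$ put
\[
|g|_{j,a}=\|g\|_{C^{j,\al}(\{|x-a|<1\})}+\lambda\|g\|_{X^j(\{|x-a|<1\})} .
\]
All constants in the estimates for these norms are independent of $\lambda$. This is what allows large data in $X$.

A \emph{weight of rate $\delta$} is a bounded function $w\ge0$ with $w(a)\le e^{\delta|a-a'|}w(a')$. We write $g=O_j(w)$ if $|g|_{j,a}\le Cw(a)$ for all $a$. We use the following standard facts.
\begin{itemize}
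\item A derivative maps $O_{j+1}(w)$ to $O_j(w)$. The trace on $y=0$ preserves $O_j(w)$.
\item $O_j(w_1)\,O_j(w_2)=O_j(w_1w_2)$. This follows from the tame estimate
\[
\|g_1g_2\|_{X^j}\le C\|g_1\|_{L^\infty}\|g_2\|_{X^j}+C\|g_1\|_{X^j}\|g_2\|_{L^\infty}.
\]
In particular, power series in small quantities converge in these norms.
\item Let $\varrho(y)=y(y+d)(\hat d-y)$. If $g=O_1(w)$ vanishes on $y=0$ and on the walls, then $g/\varrho=O_0(w)$, by Taylor's formula and Hardy's inequality.
\end{itemize}

Let $\|\cdot\|_j$ be the same norm taken over all $x\in\R$. Suppose that $\p_tg+v\cdot\nabla g=F$, either on the line or on a half with $v$ tangent to its boundary. Then
\begin{equation}\label{transport}
\|g(t)\|_0\le C\Big(\|g(0)\|_0+\int_0^t\|F\|_0\Big)\exp\Big(C\int_0^t\|v\|_1\Big).
\end{equation}
This is the usual transport estimate. It is uniform in $\lambda$ because the commutators in the $X^0$ estimate are bounded by $C\|v\|_{C^1}\|g\|_{X^0}+C\|v\|_{X^1}\|g\|_{L^\infty}$; for fractional orders see \cite{KP}.

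\subsection{Flattening of the free surface}

Choose a complex valued $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta=1$ and $\int s\vartheta(s)\,ds=i$. Choose $\zeta\in C_c^\infty(-d_*,d_*)$ equal to $1$ near $0$. Identifying $\R^2$ with $\mathbb C$, put
\[
\Theta g(x,y)=i\zeta(y)\int g(x+ys)\vartheta(s)\,ds,\qquad \Phi=\mathrm{id}+\Theta f .
\]
The operator $\Theta$ commutes with $\p_x$ and maps $O_j(w)$ on the line to $O_j(w)$ in the strip. In the Sobolev case the gain of half a derivative follows from Plancherel's theorem.

Let $f=O_2(\epsilon)$ with $\epsilon$ a small constant. Then $\Phi$ is a diffeomorphism of $\Om$, equal to the identity near the walls. On $y=0$,
\begin{equation}\label{conf}
\Phi=(x,f),\qquad \p_x\Phi=(1,f'),\qquad \p_y\Phi=N_f .
\end{equation}
By the chain rule and interpolation, composition with $\Phi^{\pm1}$ preserves bounds of type $O_1(w)$. The Laplacian pulls back to $(\det D\Phi)^{-1}\dv(G\nabla\,\cdot\,)$, where $G=(\det D\Phi)\,D\Phi^{-1}D\Phi^{-T}$. By \eqref{conf}, $D\Phi$ is conformal on $y=0$. Thus
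\begin{equation}\label{G}
G-I=O_1(\epsilon),\qquad G=I\ \text{ on $y=0$ and on the walls}.
\end{equation}

\subsection{Weighted elliptic estimates}

\begin{lem}\label{L:ell}
Let $w$ have rate $1$, and let $G$ satisfy \eqref{G} with $\epsilon$ small.
\begin{enumerate}
\item[(a)] Let $S$ be one half or the whole strip, and let $H,H_0=O_0(w)$. The problem
\[
\dv(G\nabla g)=\dv H+H_0\ \text{ in }\cD'(S),\qquad g|_{\p S}=0,
\]
has a unique bounded Lipschitz solution, and $g=O_1(w)$.
\item[(b)] Let $S$ be one half. The solution of $\dv(G\nabla g)=O_0(w)$ with boundary values $O_2(w)$ is $O_2(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $G=I$. In (b) we subtract an extension of the boundary values. Split the data by a partition of unity into pieces supported in $|x-n|<1$, $n\in\mathbb Z$. Each piece has an $H^1_0$ solution, by the Poincar\'e inequality. The width is at most $2$, so separation of variables shows that this solution decays like $e^{-\pi|x-n|/2}$. It also gives uniqueness.

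Now apply the local Schauder or Sobolev estimates up to the boundary \cite{GT}. For the whole strip, $H$ may jump at $y=0$. There the odd part of $g$ in $y$ solves a Dirichlet problem and the even part solves a conormal problem, so the estimates hold on each side. Since $\pi/2>1$, we can sum over $n$ against $w$.

For general $G$, move $\dv((G-I)\nabla g)$ to the right side and sum the Neumann series.
\end{proof}

\section{Weighted estimate of the pressure}\label{S:pressure}

\subsection{The fields and the pressure gradient}

Our unknowns are
\[
U=(U_+,U_-),\qquad U_\pm=(\phi_\pm,\omega_\pm),\qquad \phi_\pm=\ud{\psi_\pm},\qquad \omega_\pm=(\curl\La_\pm)\circ\Phi .
\]
By \eqref{trace}, $f=\frac12(\phi_+-\phi_-)$. In this section time is fixed and $U$ is arbitrary, subject to
\begin{equation}\label{Ubound}
\phi_\pm=O_2(w_\pm),\qquad \omega_\pm=O_0(w_\pm),
\end{equation}
where $w_\pm$ are small weights of rate $1/2$. Note that $w_+w_-$ has rate $1$. Bounds for functions on the physical domain refer to their compositions with $\Phi$.

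We call $U$ \emph{regular} if $\phi_\pm\in C^{3,\al}$ and $\omega_\pm\in C^{1,\al}$. Let $\bB$ be the Banach space of all $U$ with $\phi_\pm\in C^{2,\al/2}$ and $\omega_\pm\in C^{0,\al/2}$. Each quantity estimated as $O_j$ below is built from $U$ by bounded linear operators, products, power series and Neumann series. It is therefore an analytic and Lipschitz function of $U$ on a small ball of $\bB$, with values in $C^{j,\al/2}$.

Define $\psi_\pm$ on each side by $\Delta\psi_\pm=\omega_\pm\circ\Phi^{-1}$, with the values $\phi_\pm$ on $\Ga_f$ and $0$ on the wall. By Lemma \ref{L:ell}(b),
\[
\La_\pm=\nabla^\perp\psi_\pm=O_1(w_\pm),\qquad A_\pm:=\ud{\La^1_\pm}=O_1(w_\pm),\qquad \ud{\La_\pm}\cdot N_f=\phi_\pm' .
\]
Define $\Xi$ by $\Xi\circ\Phi=(\La_+^1\circ\Phi)\operatorname{Im}\Theta\phi_-'$. It is $O_1(w_+w_-)$, vanishes on the walls, and has the trace $A_+\phi_-'$ from each side. Let $\Sigma$ solve
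\begin{equation}\label{Sigma}
\curl\big(\nabla^\perp\Sigma+\nabla^\perp\Xi+\La_-\cdot\nabla\La_+\big)=0\ \text{ in }\cD'(\Om),\qquad \Sigma|_{\p\Om}=0 .
\end{equation}
Here the derivatives inside the bracket are taken on each side separately, and $\Sigma$ is continuous. After pulling back, this is the problem of Lemma \ref{L:ell}(a) in the whole strip. We define a continuous function $p$ and a function $\sigma$ by
\begin{equation}\label{p}
-\nabla p=\nabla^\perp(\Sigma+\Xi)+\La_-\cdot\nabla\La_+,\qquad \sigma=\ud\Sigma .
\end{equation}
Then
\begin{equation}\label{pbound}
\sigma=O_1(w_+w_-),\qquad \nabla p=O_0(w_+w_-),\qquad \Delta p=-\p_i\La_-^j\p_j\La_+^i=O_0(w_+w_-),
\end{equation}
the last identity holding on each side.

On $\Ga_f$ we have
\begin{gather*}
\La_-\cdot\nabla=A_-(\p_1+f'\p_2)+\phi_-'\p_2,\\
N_f\cdot(\ud{\La_+})'=\phi_+''+A_+f'',\qquad N_f\cdot\ud{\p_2\La_+}=-A_+' .
\end{gather*}
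So the normal component of \eqref{p} is, on each side,
\[
-N_f\cdot\ud{\nabla p}=\sigma'+A_-\phi_+''+A_+\phi_-''+A_+A_-f'' .
\]
Let a bar denote the mean over the two sides. Averaging gives the interface equation of \cite{SWZ,CL} in the form
\begin{equation}\label{sigma}
\sigma'+B_-\phi_+''+B_+\phi_-''=r,
\end{equation}
where
\[
B_\pm=\overline{A_\pm}\mp\tfrac12\overline{A_+A_-}=O_1(w_\pm),\qquad r=-\tfrac12N_f\cdot\big(\ud{\nabla p}+\ud{\nabla\hat p}\big).
\]

\subsection{Highest order estimate of the pressure}

\begin{lem}\label{L:gain}
For regular $U$ we have $r=O_1(w_+w_-)$. The map $U\mapsto r$ extends analytically to a small ball of $\bB$, with values in $C^{1,\al/2}$.
\end{lem}

\begin{proof}
Let $w=w_+w_-$, $P=p\circ\Phi$, and $E=\Delta P$ on each half. By \eqref{pbound}, $\nabla P$ and $H_0=\dv(G\nabla P)$ are $O_0(w)$ on each half. We first show that $E=O_0(w)$.

The function $\varrho\p_iP$ vanishes on the boundary of each half, and
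\[
\Delta(\varrho\p_iP)=\p_i(\varrho E)-(\p_i\varrho)E+2\p_y(\varrho_y\p_iP)-\varrho_{yy}\p_iP .
\]
By Lemma \ref{L:ell}(a), $\varrho\nabla^2P=\mathcal L(E,\nabla P)$ for a fixed linear operator $\mathcal L$ that preserves $O_0(w)$. Hence
\[
E=H_0-(\dv G)\cdot\nabla P-\varrho^{-1}(G-I):\mathcal L(E,\nabla P).
\]
By \eqref{G}, $\varrho^{-1}(G-I)=O_0(\epsilon)$. This equation for $E$ therefore has a unique solution in $C^{0,\al}$. It is given by a Neumann series and is $O_0(w)$. Since $U$ is regular, $\Delta P\in C^{0,\al}$ is that solution.

For $0<y<d_*$ put $P_o=P(x,y)-P(x,-y)=\int_{-y}^y\p_yP$. Then $P_o$ vanishes on $y=0$, and $\Delta(\zeta P_o)=O_0(w)$. Lemma \ref{L:ell}(b) gives $\zeta P_o=O_2(w)$. By \eqref{conf}, $\p_yP_o|_{y=0}=-2r$, so $r=O_1(w)$. The same formulas define the analytic extension.
\end{proof}

\section{Global solutions for equal strengths}\label{S:global}

\subsection{Equations for the free surface, the vorticity and the current}

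Put
\begin{align*}
v_\pm&=D\Phi^{-1}\big(\La_\pm\circ\Phi-\Theta\phi_\pm'\big)=O_1(w_\pm),\\
Q_\pm&=\big(\p_2\La_\mp\cdot\nabla\La_\pm^1-\p_1\La_\mp\cdot\nabla\La_\pm^2\big)\circ\Phi=O_0(w_+w_-).
\end{align*}
The fields $v_\pm$ are tangent to the walls. They are also tangent to $y=0$, because there $\La_\pm\cdot N_f=\phi_\pm'=\Theta\phi_\pm'\cdot N_f$. Consider the system
\begin{equation}\label{red}
(\p_t\mp\p_x)\phi_\pm=\sigma,\qquad (\p_t\mp\p_x+v_\mp\cdot\nabla)\omega_\pm=Q_\pm,
\end{equation}
which we abbreviate as $\p_tU=\mathcal G(U)$.

\begin{lem}\label{L:equiv}
Let $U(t)$ be a $C^1$ curve in $\bB$, and let $U(t_0)$ be regular and satisfy \eqref{Ubound}. Then \eqref{els} holds at $t_0$ if and only if \eqref{red} does. The pressure is then given by \eqref{p}.
\end{lem}

\begin{proof}
The kinematic conditions $(\p_t\pm\p_x)f=\phi_\pm'$ are equivalent to $(\p_t-\p_x)\phi_+=(\p_t+\p_x)\phi_-$. So they hold under either system. They give
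\[
D\Phi^{-1}(Z_\pm\circ\Phi-\p_t\Phi)=\pm e_1+v_\pm .
\]
Hence the second equation of \eqref{red} is the curl of the first equation of \eqref{els}. They also show that $\Pi_\pm=(\p_t\mp\p_1)\psi_\pm$ has the traces
\begin{equation}\label{Pi}
\ud{\Pi_\pm}=(\p_t\mp\p_x)\phi_\pm+A_\pm\phi_\mp' .
\end{equation}

Assume \eqref{red}. On each side, $\Pi_+$ and $\Sigma+\Xi$ have the same Laplacian and the same boundary values. So they are equal, and \eqref{p} is the equation for $\La_+$. The function $\La_-\cdot\nabla\psi_+$ vanishes on the walls and satisfies
\[
\nabla^\perp(\La_-\cdot\nabla\psi_+)=\La_-\cdot\nabla\La_+-\La_+\cdot\nabla\La_-,\qquad
\ud{\La_-\cdot\nabla\psi_+}=A_-\phi_+'-A_+\phi_-' .
\]
The same argument gives $\Pi_-=\Sigma+\Xi+\La_-\cdot\nabla\psi_+$. This is the equation for $\La_-$, with the same pressure.

Conversely, assume \eqref{els}. By \eqref{Pi}, $\Pi_+-\Xi$ is continuous. It solves \eqref{Sigma}, so it equals $\Sigma$. Taking the trace gives the first equation of \eqref{red}.
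\end{proof}

\subsection{Diagonalization and the null condition}

The first equation of \eqref{red} seems to lose a derivative. Differentiating it twice and using \eqref{sigma}, we find
\[
\p_t\begin{pmatrix}\phi_+''\\ \phi_-''\end{pmatrix}
+\begin{pmatrix}-1+B_-&B_+\\ B_-&1+B_+\end{pmatrix}\p_x\begin{pmatrix}\phi_+''\\ \phi_-''\end{pmatrix}
=r_1\begin{pmatrix}1\\1\end{pmatrix},
\]
where $r_1=r'-B_-'\phi_+''-B_+'\phi_-''$. By Lemma \ref{L:gain}, $r_1=O_0(w_+w_-)$. Let $\theta_\pm$ be the small roots of
\[
2\theta_\pm=\pm(1+\theta_\pm)(B_\mp\theta_\pm-B_\pm),\qquad\text{and put}\quad c_\mp=(1+\theta_\pm)B_\mp .
\]
Then $(1,\theta_+)$ and $(\theta_-,1)$ are left eigenvectors of the matrix, with eigenvalues $-1+c_-$ and $1+c_+$. Each $\theta_\pm$ is $B_\pm$ times an analytic function of $(B_+,B_-)$. Hence $\theta_\pm,c_\pm=O_1(w_\pm)$. Define
\[
Y_\pm=\phi_\pm''-\phi_\pm+\theta_\pm\phi_\mp'',\qquad V_\pm=(Y_\pm,\omega_\pm),\qquad V=(V_+,V_-)=\mathcal V(U).
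\]

\begin{lem}\label{L:diag}
The map $\mathcal V$ is an analytic diffeomorphism between neighborhoods of $0$ in $\bB$ and in $C^{0,\al/2}$. For small weights, \eqref{Ubound} is equivalent to $V_\pm=O_0(w_\pm)$, and $U$ is then regular exactly when $V\in C^{1,\al}$. For $C^1$ curves of such regular states, \eqref{red} is equivalent to
\begin{equation}\label{diag}
(\p_t\mp\p_x+\mathbf v_\mp\cdot\nabla)V_\pm=\mathbf F_\pm,\qquad \mathbf v_\mp=O_1(w_\mp),\qquad \mathbf F_\pm=O_0(w_+w_-).
\end{equation}
Here $\mathbf v_\mp\cdot\nabla$ means $c_\mp\p_x$ on $Y_\pm$ and $v_\mp\cdot\nabla$ on $\omega_\pm$. The coefficients $\mathbf v$ and $\mathbf F$ are Lipschitz functions of $V\in C^{0,\al/2}$, with values in $C^{1,\al/2}$ and $C^{0,\al/2}$.
\end{lem}

\begin{proof}
We invert $\mathcal V$ by iterating
\[
\phi_\pm=(\p_x^2-1)^{-1}(Y_\pm-\theta_\pm\phi_\mp'').
\]
This is a contraction in $\bB$. The operator $(\p_x^2-1)^{-1}$ has the kernel $-\frac12e^{-|x|}$, so it maps $O_0(w_\pm)$ to $O_2(w_\pm)$. Since $\theta_\pm\phi_\mp''=O_0(w_+w_-)$, the iteration preserves \eqref{Ubound}. The statement on regularity is the case $X=C^{2,\al}$, with constant weights and small $\lambda$.

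Assume \eqref{red} at one time. Multiplying by the eigenvectors gives
\[
\big(\p_t+(\mp1+c_\mp)\p_x\big)Y_\pm=(1+\theta_\pm)r_1-\sigma-c_\mp\phi_\pm'+\phi_\mp''\big(\p_t+(\mp1+c_\mp)\p_x\big)\theta_\pm .
\]
By Lemma \ref{L:equiv} we may take the trace of \eqref{els}:
\[
\p_tA_\pm=-(\mp1+A_\mp)A_\pm'-\ud{\p_1p}=O_0(w_\pm).
\]
Substituting this expresses $\p_t\theta_\pm$ as a function of $U$ that is $O_0(w_\pm)$. This defines $\mathbf F_\pm$ and proves \eqref{diag}.

Write \eqref{diag} as $\p_tV=\mathcal H(V)$. Applied to the line $U+t\mathcal G(U)$ at $t=0$, the computation gives $D\mathcal V(U)\mathcal G(U)=\mathcal H(\mathcal V(U))$. Since $D\mathcal V(U)$ is invertible, the two systems are equivalent.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\textbf{Step 1: uniform bounds.} Take $\lambda=0$ or $\lambda=\epsilon_0/(1+\cE^X)$, and put
\[
w_\pm(a)=C\sup_{a'}e^{-|a-a'|/2}\big(\rho_\pm+\lambda\rho_\pm^X\big)(0,a').
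\]
These weights have rate $1/2$, and $|V_\pm(0)|_{0,a}\le w_\pm(a)$ for a suitable $C$. A local norm at $a$ is bounded by a constant times the integral of the local norms over $(a-2,a+2)$. Hence $\|w_\pm\|_{L^1}+\|w_\pm\|_{L^\infty}\le C\epsilon_0$.

Let $V^{(0)}=0$. Let $V^{(n+1)}$ solve the linear equations \eqref{diag}, with $\mathbf v$ and $\mathbf F$ computed from $V^{(n)}$, and with initial value $V(0)$. We claim that
\begin{equation}\label{ind}
|V^{(n)}_\pm(t)|_{0,a}\le C_*w_\pm(a\pm t)\qquad\text{for all }t\ge0,\ a\in\R .
\end{equation}
Assume this for $n$. Consider the plus equation in the coordinate $x+t$. By Lemma \ref{L:diag}, near the point $x+t=a$,
\[
|\mathbf v_-|_1\le CC_*w_-(a-2t),\qquad |\mathbf F_+|_0\le CC_*^2\,w_+(a)\,w_-(a-2t).
\]
The time integrals of these bounds are at most $CC_*\epsilon_0$ and $CC_*^2\epsilon_0w_+(a)$. In particular, a characteristic moves by less than $1$ in this coordinate during the whole evolution. So the solution on $|x+t-a|<1$ is unchanged if we multiply $\mathbf v_-$, $\mathbf F_+$ and the datum by a cutoff equal to $1$ on $|x+t-a|\le2$. Then \eqref{transport} gives
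\[
|V_+^{(n+1)}(t)|_{0,a-t}\le C_0\big(1+C_*^2\epsilon_0\big)e^{CC_*\epsilon_0}\,w_+(a).
\]
The minus equation is treated in the same way. Choosing $C_*=2C_0$ and then $\epsilon_0$ small proves \eqref{ind}.

\textbf{Step 2: convergence.} Suppose that $m\ge2$ or $s\ge4$. By \eqref{ind} with $\lambda>0$, the iterates are bounded in $C^{1,\al}$. The Lipschitz property in Lemma \ref{L:diag} and the transport estimate give, on each interval $[0,T]$,
\begin{equation}\label{diff}
\|(V^{(n+1)}-V^{(n)})(t)\|_{C^{0,\al/2}}\le C_{T,\lambda}\int_0^t\|V^{(n)}-V^{(n-1)}\|_{C^{0,\al/2}} .
\end{equation}
So the iterates converge to a global solution $V$ of \eqref{diag} that satisfies \eqref{ind}. By interpolation, $V$ is continuous in $C^{1,\al/2}$. By the equation it is $C^1$ in $C^{0,\al/2}$. Lemmas \ref{L:diag} and \ref{L:equiv} turn it into a solution of \eqref{els}. The two choices of $\lambda$ give \eqref{env1} and \eqref{env2}. Together with \eqref{pbound}, these bound all the quantities \eqref{class} uniformly in time.

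Any other solution bounded in $C^{2,\al}$ is continuous in time in the unweighted norm with $\lambda=0$, by interpolation. So it is small and regular for a short time after any time at which it agrees with ours. There it solves \eqref{diag}. The estimate \eqref{diff} for the difference, with Gronwall's lemma, gives uniqueness.

\textbf{Step 3: the cases $X=C^{1,\al}$ and $X=H^3$.} Mollify $\phi_\pm(0)$, and mollify an extension of $\omega_\pm(0)$ from each half. The new data obey the same bounds up to a constant, and their local $C^{2,\al}$ norms are integrable. The iterates do not depend on the choice of norm. So Steps 1 and 2 give global solutions that satisfy \eqref{env1}, \eqref{env2} and \eqref{pbound} uniformly, with the envelopes of the original data. Their time derivatives are bounded by \eqref{els}. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution with the same bounds. \qed

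\section{Blow-up for the amplitude equation}\label{S:hiz}

For $F\in\cW$ define
\[
\cD[F](x)=\frac3\pi\int_\R\frac{\big(F(x+s)-F(x)-sF'(x)\big)^2}{s^4}\,ds,\qquad \cQ[F]=2(|D|F)F''+\cD[F].
\]
The Littlewood--Paley pieces of $F$ satisfy
\begin{equation}\label{LP}
\|\Delta_jF\|_{L^\infty}\le C\min\big(1,2^{-(2+\al)j}\big)\|F\|_{\cW},\qquad j\in\mathbb Z .
\end{equation}
Let $F_n=\sum_{|j|\le n}\Delta_jF$. Its Fourier transform is integrable and has compact support in $\R\setminus\{0\}$. We have $F_n\to F$ in $\dot H^{1/2}$. By \eqref{LP}, the functions $F_n'$, $F_n''$, $|D|F_n$ and $|D|F_n'$ converge uniformly. The Taylor remainder in $\cD[F]$ is at most $\min(s^2\|F''\|_{L^\infty},2|s|\|F'\|_{L^\infty})$, so $\cQ[F_n]\to\cQ[F]$ uniformly as well. In particular, $F'$ and $\cQ[F]$ vanish at infinity, and $|D|F$ is Lipschitz.

\begin{lem}\label{L:id}
For $F\in\cW$ we have $|D|\cB(F,F)=-\cQ[F]$.
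\end{lem}

\begin{proof}
By the approximation above, it suffices to compare symmetric symbols. Let $a\le a'$ be the absolute values of $\xi_1,\xi_2$. We have
\[
\frac{e^{i\xi s}-1-i\xi s}{s^2}=-\int_0^\xi(\xi-t)e^{its}\,dt .
\]
By Plancherel's theorem, the symbol of $\cD$ vanishes if $\xi_1\xi_2>0$. If $\xi_1\xi_2<0$, it equals
\[
6\int_0^a(a-t)(a'-t)\,dt=3a^2a'-a^3 .
\]
The symbol of $-2(|D|F)F''$ is $aa'(a+a')$. So the symbol of $-\cQ$ is $aa'(a+a')$ in the first case and $a(a'-a)^2$ in the second. In both cases this is $|\xi_1+\xi_2|\,b(\xi_1,\xi_2)$.
\end{proof}

\begin{lem}\label{L:ineq}
For $F\in\cW$ and $x\in\R$ we have $|F'(x)|^3\le C\|F\|_{\dot H^{1/2}}\,\cD[F](x)$.
\end{lem}

\begin{proof}
Fix $g\in C_c^\infty(\R)$ with $\int g=0$ and $\int sg(s)\,ds=1$. For $R>0$,
\[
F'(x)=\frac1{R^2}\int g\Big(\frac sR\Big)F(x+s)\,ds-\frac1{R^2}\int g\Big(\frac sR\Big)\big(F(x+s)-F(x)-sF'(x)\big)\,ds .
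\]
Since $\|g(\cdot/R)\|_{\dot H^{-1/2}}=CR$, the first term is at most $CR^{-1}\|F\|_{\dot H^{1/2}}$. By Cauchy--Schwarz, the second is at most $CR^{1/2}\cD[F](x)^{1/2}$. Optimize in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For a nonconstant monotone function, the integral $\iint|F_0(x)-F_0(x')|^2|x-x'|^{-2}\,dx\,dx'$ diverges. So $F_0'$ takes both signs, and $m_0>0$. The supremum is attained, because $F_0'$ vanishes at infinity.

By Lemma \ref{L:id}, $\p_\tau F_x=\gamma\cQ[F]$, which is \eqref{key}. Thus $F_x$ is Lipschitz in $\tau$ with values in $L^\infty$. By \eqref{LP}, $F_{xx}$, $|D|F$ and $\cQ[F]$ are then continuous in $(\tau,x)$. So $F_x$ is $C^1$.

Let $x(\tau)$ solve $\dot x=-2\gamma(|D|F)(\tau,x)$, starting at a point where $m_0$ is attained. Put $m(\tau)=(\sgn\gamma)F_x(\tau,x(\tau))$. By \eqref{key} and Lemma \ref{L:ineq},
\[
\dot m=|\gamma|\,\cD[F](x(\tau))\ge\frac{|\gamma|}{CE}\,|m|^3,\qquad m(0)=m_0 .
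\]
Since $m$ is bounded on $[0,T]$, we get $T\le CE/(2|\gamma|m_0^2)$.

Finally, $H^r\subset\cW$ for $r>5/2$ and small $\al$. For an $H^r$ solution,
\[
\frac d{d\tau}\|F\|_{\dot H^{1/2}}^2=-2\gamma\int F_x\,\cB(F,F)\,dx=0,
\]
because $b$ is symmetric in the three frequencies $\xi_1,\xi_2,-\xi_1-\xi_2$, whose sum is zero. So we may take $E=\|F_0\|_{\dot H^{1/2}}$ for every $T$.
\end{proof}

\section{Instability of the other planar sheets}\label{S:unstable}

We assume the hypotheses of Theorem \ref{T2} and work in the frame \eqref{frame}. Let $\mathcal S_0$ be the space of Schwartz functions whose Fourier transforms have compact support in $\R\setminus\{0\}$. Subscripts $t,x,y$ denote derivatives.

\subsection{An integral identity}

\begin{lem}\label{L:q}
Let $F\in\cW$ and $\varphi\in\mathcal S_0$. Put $\chi=e^{-|y||D|}F$, $\Psi=-e^{-|y||D|}|D|^{-1}\varphi'$ and
\[
q=(\chi_x^2-\chi_y^2)\Psi_{xy}-2\chi_x\chi_y\Psi_{xx}-\chi_x\big(F_{xx}\Psi_y+2F_x\Psi_{xy}\big).
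\]
Then
\[
\iint_{y<0}q=-\iint_{y>0}q=\int\varphi\,\cQ[F]\,dx .
\]
\end{lem}

\begin{proof}
The function $q$ is odd in $y$. By the approximation of Section \ref{S:hiz}, it again suffices to compare symbols. Let $\xi_1,\xi_2$ be the frequencies of the two copies of $F$, with $\xi_1$ belonging to $\chi$ in the last term. Let $\xi_3=-\xi_1-\xi_2$ be the frequency of $\Psi(\cdot,0)$. Integration over $y<0$ gives the symbol
\[
i\,\frac{\xi_3^2\big(\xi_1|\xi_2|+\xi_2|\xi_1|\big)-\xi_3|\xi_3|\big(\xi_1\xi_2+|\xi_1\xi_2|\big)}{|\xi_1|+|\xi_2|+|\xi_3|}
+i\,\frac{\xi_1\xi_2|\xi_3|(\xi_3-\xi_1)}{|\xi_1|+|\xi_3|}.
\]
It is odd, so we may assume $\xi_3>0$. There are two cases, with $a,a'>0$.
\begin{itemize}
\item If $(\xi_1,\xi_2)=(-a,-a')$, the two terms are $-2iaa'\xi_3$ and $iaa'\xi_3$. Their sum is $-iaa'\xi_3$.
\item If $\{\xi_1,\xi_2\}=\{a,-a'\}$, then $\xi_3=a'-a$ and the first term vanishes. The second is $-ia\xi_3(a'-2a)$ or $-iaa'\xi_3$, according to the order. The mean of these is $-ia\xi_3^2$.
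\end{itemize}
In both cases the symmetrized symbol is $-i\xi_3\,b(\xi_1,\xi_2)$. Since $\Psi_x(\cdot,0)=|D|\varphi$, the integral equals $-\int\varphi\,|D|\cB(F,F)$. Now apply Lemma \ref{L:id}.
\end{proof}

\subsection{Convergence to the amplitude equation}

Fix a nonzero $F_0\in C_c^\infty(\R)$, and an even $\zeta_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Consider the data
\begin{equation}\label{data}
f^0=\e F_0,\qquad v^0=0,\qquad \La_\pm^0=z_\pm\nabla^\perp\big(f^0(x_1)\,\zeta_0(x_2-f^0(x_1))\big)
\end{equation}
in the wide strip $\R\times(-Ld,L\hat d)$. They satisfy the constraints, with $\phi=0$ in \eqref{trace}.

\begin{prop}\label{P}
There is $T_0<\infty$, depending only on $F_0$, $\zeta_0$ and the four speeds, with the following property. Let $M,\delta>0$. If $\e$ is small enough and $L\ge\e^{-\delta}$, then no solution on $[0,T_0/\e]$ with the data \eqref{data} satisfies
\begin{equation}\label{hyp}
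\|\La(t)\|_{C^{1,\al}}\le M\e\qquad\text{for }0\le t\le T_0/\e .
\end{equation}
\end{prop}

\begin{proof}
Suppose that such solutions exist along a sequence $\e\to0$. We will bound $T_0$ independently of $M$ and $\delta$. We pass to subsequences freely. Constants in $O(\cdot)$ may depend on $M$ and on the test functions.

\textbf{Step 1: bounds.} On a side with nonzero background field we have $f_x=\ud{h^2}/\ud{h^1}$, and $f$ is a multiple of $\ud{\psi_+}-\ud{\psi_-}$. Also $f_t=\ud{Z_+}\cdot N_f$. So \eqref{hyp} gives
\begin{equation}\label{fb}
\|f_x\|_{C^{1,\al}}+\|f_t\|_{C^{1,\al}}=O(\e),\qquad \|f\|_{L^\infty}+\|\psi_\pm\|_{L^\infty}=O(\e L).
\end{equation}
From now on we use the area preserving coordinates $x=x_1$, $y=x_2-f$, and $\nabla=(\p_x,\p_y)$. Extend $\psi_\pm$ by zero beyond the walls. For small $\e$ we have $|f_x|\le1$. Lemma \ref{L:energy}, the trace inequality and \eqref{trace} then give
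\begin{equation}\label{eb}
\|\nabla\psi_\pm\|_{L^2}+\|\phi\|_{\dot H^{1/2}}+\|f+\phi/\kappa\|_{\dot H^{1/2}}\le E\e,
\end{equation}
where \emph{$E$ does not depend on $M$, $\delta$ or $T_0$}.

\textbf{Step 2: the weak formulation.} Write $\psi=\psi_+$ and $\tilde\psi=\psi_-$. In the new coordinates $\La_+=(-\psi_y,\psi_x-f_x\psi_y)$, and the material derivative along $Z_-$ is
\[
\mathsf D=\p_t+(z_--\tilde\psi_y)\p_x+(\tilde\psi_x-z_-f_x-f_t)\p_y .
\]
This field is divergence free and tangent to $y=0$. Let $\Psi(x,y)$ be continuous, smooth on each closed half plane, rapidly decaying, and zero near the walls. The test field $W=(-\Psi_y,\Psi_x-f_x\Psi_y)$ is divergence free in the physical variables, with continuous normal component. So the pressure drops out, and
\[
\frac d{dt}\iint\La_+\cdot W=\iint\La_+\cdot\mathsf DW .
\]
Expanding with \eqref{hyp} and \eqref{fb}, we get
\begin{equation}\label{weak}
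\frac d{dt}\Big(\iint\nabla\psi\cdot\nabla\Psi+O(\e^2)\Big)=\iint z_-\nabla\psi\cdot\nabla\Psi_x+\iint R+O(\e^3),
\end{equation}
where the quadratic part is
\begin{align*}
R={}&-z_-f_x\psi_y\Psi_{xx}-\psi_x(\p_t+z_-\p_x)(f_x\Psi_y)\\
&+\nabla\psi\cdot\big(-\tilde\psi_y\p_x+(\tilde\psi_x-z_-f_x-f_t)\p_y\big)\nabla\Psi .
\end{align*}
The errors are linear in $\Psi$, and are controlled by the $L^1$ norms of $\nabla\Psi$ and $\nabla^2\Psi$ on the two half planes. The same identity holds with $+$ and $-$ exchanged.

For $\varphi\in\mathcal S_0$, take the function $\Psi$ of Lemma \ref{L:q}, multiplied by $\zeta_0(2y/(d_*L))$. By \eqref{fb} it vanishes near the walls. Its Laplacian on each half plane is $O(e^{-cL})$ in $L^1$, which is smaller than any power of $\e$. Up to negligible errors, Green's formula and \eqref{trace} give
\begin{align*}
\iint\nabla\psi\cdot\nabla\Psi&=\int\varphi\,\big(2f_t+(z_++\hat z_+)f_x\big)\,dx,\\
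\iint z_-\nabla\psi\cdot\nabla\Psi_x&=-\int\varphi\,\big((z_-+\hat z_-)f_{tx}+(z_+z_-+\hat z_+\hat z_-)f_{xx}\big)\,dx .
\end{align*}
By \eqref{frame}, the identity \eqref{weak} becomes
\begin{equation}\label{surf}
\frac d{dt}\Big(2\int\varphi\,(f_t+\kappa f_x)\,dx+O(\e^2)\Big)=\iint R+O(\e^3),\qquad \iint R=O(\e^2).
\end{equation}

\textbf{Step 3: the other waves escape.} Let $J(t,a)$ be one of the functions
\[
\frac1\e\iint\nabla\psi_\pm(t,x,y)\cdot\nabla\Psi(x-a,y)\,dx\,dy,\qquad \frac1\e\int\varphi(x-a)f_t(t,x)\,dx .
\]
Here $\Psi$ is smooth with compact support in one open half plane, and $\varphi\in\mathcal S_0$. By \eqref{eb} and $f_t=\phi_x$, the function $J(t,\cdot)$ is bounded in $L^2(\R)$. By \eqref{weak} or \eqref{surf},
\[
\p_t(J+e_1)+z\,\p_aJ=e_2,
\]
where the errors $e_1$, $\p_ae_1$ and $e_2$ are $O(\e)$ uniformly. The speed $z$ is one of $z_\pm,\hat z_\pm,\kappa$, so $z\ne0$ by \eqref{frame}. Hence $J(t+s,0)=J(t,-zs)+O(\e(1+s))$, and
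\[
\e^{1/2}\int_0^{\e^{-1/2}}|J(t+s,0)|^2\,ds\le\frac{2\e^{1/2}}{|z|}\|J(t,\cdot)\|_{L^2}^2+O(\e)=O(\e^{1/2}).
\]
In the slow time $\tau=\e t$, it follows that $J(\tau/\e,0)\to0$ in $L^2(0,T_0)$. Along a subsequence this holds for almost every $\tau$, simultaneously for countable dense families of $\Psi$ and $\varphi$. We call such $\tau$ good.

\textbf{Step 4: the limit.} By \eqref{fb} and \eqref{eb}, the functions $\e^{-1}(f+\phi/\kappa)$ are bounded in $\cW$. By \eqref{surf}, their pairings with $\mathcal S_0$ are Lipschitz in $\tau$, up to errors $O(\e)$. So a subsequence converges weakly in $\dot H^{1/2}$, for every $\tau\in[0,T_0]$, to some $F(\tau)$. The limit is bounded in $\cW$, and
\[
F(0)=F_0,\qquad \|F(\tau)\|_{\dot H^{1/2}}\le E .
\]

Let $\tau$ be good. By Step 3, $\phi/\e\rightharpoonup0$ in $\dot H^{1/2}$. With \eqref{fb} this gives
\[
f_t/\e\to0,\qquad f_x/\e\to F_x\qquad\text{in }C^1_{\rm loc}(\R).
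\]
By \eqref{hyp}, $\nabla\psi_\pm/\e$ is precompact for locally uniform convergence on each closed half plane. By Step 3, \eqref{eb} and \eqref{trace}, any limit is the square integrable gradient of a harmonic function whose tangential derivative on $y=0$ is $z_\pm F_x$. Such a gradient is unique, by odd reflection of the difference of two of them. Therefore
\[
\nabla\psi_\pm/\e\to z_\pm\nabla\chi,\qquad \chi=e^{-|y||D|}F(\tau).
\]
Insert these limits in $R$ and use $\Psi_{yy}=-\Psi_{xx}$. We find that $R/\e^2$ tends to $z_+z_-q$ in $y<0$ and to $\hat z_+\hat z_-q$ in $y>0$.

Now divide \eqref{surf} by $\e$ and integrate over $0\le t\le\tau/\e$. Dominated convergence, \eqref{frame} and Lemma \ref{L:q} give
\[
2\kappa\int\varphi\,\big(F_x(\tau)-F_0'\big)\,dx=2z_+z_-\int_0^\tau\!\!\int\varphi\,\cQ[F]\,dx\,d\tau'\qquad\text{for all }\varphi\in\mathcal S_0 .
\]
A bounded function that annihilates $\mathcal S_0$ is constant, and $F_x$ and $\cQ[F]$ vanish at infinity. So $F$ solves \eqref{hiz} on $[0,T_0]$, with $\gamma=z_+z_-/\kappa\ne0$. Theorem \ref{T3} gives $T_0\le CE/(|\gamma|m_0^2)$. Any larger $T_0$ has the required property.
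\end{proof}

\subsection{Norm inflation}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Put $\nu=m+\al$ in the H\"older case and $\nu=s-1$ in the Sobolev case. Let $\e=\eta_1L^{-\nu}$, with $\eta_1>0$ fixed and $L\to\infty$. The map
\[
(\La,f)\longmapsto\big(\La(Lt,Lx),\ L^{-1}f(Lt,Lx_1)\big)
\]
takes solutions in the wide strip to solutions in $\Om$. The image of \eqref{data} is supported in $|x|\le C/L$. Its norm in (i), taken in the original frame, is at most $C\e L^\nu=C\eta_1$. Choose $\eta_1$ so that $C\eta_1\le\eta$.

Suppose that this datum has a solution with $\|\La\|_X\le K$ up to the time $T=T_0/(\e L)$, and scale it back. Then the top order seminorm, $[\nabla^m\La]_{C^\al}$ or $\|\nabla^s\La\|_{L^2}$, is at most $KL^{-\nu}=K\e/\eta_1$. By Lemma \ref{L:energy}, $\|\La\|_{L^2}\le C\e$.

As long as $|f_x|\le1$ and $|f|\le d_*L/2$, the two domains are uniformly Lipschitz. Interpolation then gives \eqref{hyp} with $M=C(1+K/\eta_1)$. For large $L$, \eqref{fb} improves both conditions on $f$. By continuity, \eqref{hyp} holds on all of $[0,T_0/\e]$. This contradicts Proposition \ref{P}, with $\delta=1/(2\nu)$, when $L$ is large.
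\end{proof}

\subsection{Generic data}\label{S:generic}

We first define $\mathcal X^{m,\al}$. Pull the stream functions back to the reference strip by the maps $x_2=y+(1+y/d)f$ for $y<0$ and $x_2=y+(1-y/\hat d)f$ for $y>0$. A datum is then a tuple $\mathbf y=(f,\phi,\psi_\pm,\hat\psi_\pm)$, with $v^0=\phi'$. The constraints are linear: the stream functions vanish on the walls and have the traces \eqref{trace} on $y=0$. The tuples with
\[
\|\mathbf y\|=\int_\R\|\mathbf y\|_{C^{m+1,\al}(\{|x-a|<1\})}\,da<\infty
\]
form a Banach space, and $\mathcal X^{m,\al}$ is its open subset $\{-d<f<\hat d\}$. The data constructed in (i) for $X=C^{m,\al}$ satisfy $\|\mathbf y\|\le C\eta$.

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Let $\mathcal A_K$ be the set of data that have a global solution for which the quantities \eqref{class} and $\|\La\|_{C^{m,\al}}$ never exceed $K$. It suffices to show that each $\mathcal A_K$ is closed and has empty interior.

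Let $\mathbf y_n\in\mathcal A_K$ converge locally uniformly to $\mathbf y\in\mathcal X^{m,\al}$. By \eqref{els}, the corresponding solutions are uniformly Lipschitz in time. After flattening, a subsequence converges locally uniformly together with its first spatial derivatives, and the pressure gradients converge weak-$*$. The limit is a solution with datum $\mathbf y$ and the same bounds. So $\mathbf y\in\mathcal A_K$. In particular, $\mathcal A_K$ is closed.

Suppose that $\mathcal A_K$ contains the ball of radius $r_0$ about $\mathbf y_0$, with $r_0$ small. The set $\mathcal A_K$ and the norm are invariant under horizontal translations. Hence
\[
\mathbf y_0(\cdot+a)+\mathbf y\in\mathcal A_K\qquad\text{for all }a\in\R,\ \|\mathbf y\|<r_0 .
\]
As $a\to\infty$, these data converge locally uniformly to $\mathbf y$. So $\mathcal A_K$ contains the ball of radius $r_0$ about $0$. This contradicts (i).
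\end{proof}

\end{document}
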